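# Equidistribution of preperiodic points at Diophantine valuations

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

The equidistribution theorem for small points over number fields is due to Szpiro–Ullmo–Zhang [SUZ], Chambert-Loir [CL] and Yuan [Yua]. In dynamics, it says that Galois orbits of generic preperiodic points approach the equilibrium measure at every place. A dynamical system over $\mathbb C$ or $\mathbb Q_p$ is seldom defined over a number field, but it is always defined over a finitely generated field. Over such fields Yuan–Zhang [YZ] made two equidistribution conjectures, one for small points and one for preperiodic points.

Guo–Shang–Yang–Yuan [GSYY] proved equidistribution of numerically small points at fully transcendental valuations. They also showed that it fails, for the square map over $\mathbb Q(t)$, at every valuation induced by an embedding into a local field. These are exactly the valuations that a system over a local field provides. Their points are not preperiodic, so the second conjecture was left undecided there.

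This paper proves the conjecture for preperiodic points, in every dimension, at all valuations satisfying a very weak Diophantine condition. In positive characteristic the points are assumed separable. The condition holds for all fully transcendental valuations and for almost every $p$-adic or complex embedding. In these cases we also obtain a power-saving error term.

### 1.1 The conjecture for preperiodic points

Throughout, $k$ is $\mathbb Z$ or a perfect field, and $F$ is a finitely generated extension of $\mathrm{Frac}(k)$. A *valuation* of $F$ is a non-trivial absolute value, required to be trivial on $k$ when $k$ is a field.

A *polarized dynamical system* $(X,f,L)$ over $F$ consists of a projective variety $X$, an endomorphism $f$, and an ample line bundle $L$ with $f^*L\simeq qL$ for an integer $q\ge2$. Let $\overline L$ be the $f$-invariant adelic extension of $L$. For a valuation $v$, write $X_v^{\rm an}$ for the analytic space of $X_{F_v}$. A closed subvariety $V\subset X$ of dimension $n$ carries the probability measure
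$$\mu_{V,v}=c_1(\overline L|_V)_v^n/\deg_L(V).$$
For $x\in X(\overline F)$, let $\mu_{x,v}$ be the average of the Dirac masses on $X_v^{\rm an}$ at the conjugates of $x$ over $F$. A sequence in $V(\overline F)$ is *generic* in $V$ if it eventually leaves each proper closed subset of $V$.

**Conjecture 1.1.1** (Yuan–Zhang [YZ, §1.4.2]). *Let $\{x_m\}$ be a generic sequence of preperiodic points of $X$. Then $\mu_{x_m,v}\to\mu_{X,v}$ weakly for every valuation $v$ of $F$.*

For number fields this is [Yua]. For divisorial valuations of function fields it is due to Faber [Fab] and Gubler [Gub]. Moriwaki [Mor] and Chen–Moriwaki [CM] proved versions in which $v$ is integrated against a measure on a space of valuations. The fully transcendental case follows from [GSYY, Thm. 1.3.1]. When $F$ is transcendental over $\mathbb Q$, none of these results applies to an individual embedding of $F$ into a local field.

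### 1.2 Equidistribution at Diophantine valuations

Assume from now on that $b=\mathrm{tr.deg}(F/\mathrm{Frac}(k))\ge1$. Choose a transcendence basis $t=(t_1,\dots,t_b)$ and put $A=k[t]$. For nonzero $P\in A$, define
$$\mathrm{size}(P)=\begin{cases}\deg P,&k\text{ a field},\\ \deg P+m(P),&k=\mathbb Z,\end{cases}$$
where $m(P)$ is the logarithmic Mahler measure. The *transcendence measure* of $v$ is
$$\phi_v(T)=\sup\{-\log|P|_v:\ 0\ne P\in A,\ \mathrm{size}(P)\le T\}.$$

**Definition 1.2.1.** The valuation $v$ is *Diophantine* if, for some $\delta<2^{-b}$, we have $\phi_v(T)\le\exp(T^\delta)$ for all large $T$. It has *finite type* if $\phi_v$ is bounded by a polynomial.

Neither notion depends on $t$. Note that the first condition allows values $|P|_v$ as small as $\exp(-\exp(\mathrm{size}(P)^\delta))$.

Two further notions are needed for the error term. A *Fubini–Study function* on $X_v^{\rm an}$ is a function
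$$g=\log\frac{\max_i|\sigma_i|}{\max_j|\sigma'_j|},$$
where $(\sigma_i)$ and $(\sigma_j')$ are finite families in one space $H^0(X,aL)$, each without a common zero. These functions span a dense subspace of $C(X_v^{\rm an})$. The *obstruction index* $\omega(x)$ of $x\in V(\overline F)$ is the least $N$ such that some element of $H^0(X,NL)$ vanishes at $x$ but not on $V$.

**Theorem 1.2.2** (equidistribution). *Let $(X,f,L)$ be a polarized dynamical system over $F$, let $V\subset X$ be a closed subvariety of positive dimension, and fix $y\in X(\overline F)$. Let $\{x_m\}$ be a sequence in $V(F^{\rm sep})$, generic in $V$, each term of which is preperiodic or an iterated preimage of $y$.*

1. *For every Diophantine valuation $v$, we have $\mu_{x_m,v}\to\mu_{V,v}$ weakly.*
2. *If $v$ has finite type, there is $c>0$, depending only on $v$, such that for every Fubini–Study function $g$,*
$$\int g\,d\mu_{x_m,v}-\int g\,d\mu_{V,v}=O\big(\omega(x_m)^{-c}\big).$$

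In particular, Conjecture 1.1.1 holds in characteristic zero at every Diophantine valuation. No smoothness or reduction hypothesis is imposed, and $V$ need not be preperiodic. For quantitative results over number fields, see Yap [Yap].

**Corollary 1.2.3** (almost every embedding).

1. *Let $Y$ be a smooth variety over $\mathbb Q$ with function field $F$, and let $K$ be a local field of characteristic zero. Almost every point of $Y(K)$ defines an embedding $F\to K$ at which Conjecture 1.1.1 holds, with the error term above, for all systems and all sequences simultaneously.*
2. *For $F=\mathbb Q(t)$, the same holds for all values of $t$ in $\mathbb C_p$ or $\mathbb C$ outside a set of Hausdorff dimension zero.*

The numbers $e$ and $\pi$ have finite type [Wal], so they give explicit examples. At all the embeddings of $\mathbb Q(t)$ in part (1), equidistribution of numerically small points fails by [GSYY, Thm. 1.2.1].

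We do not prove Conjecture 1.1.1 in full. Our method says nothing about valuations violating Definition 1.2.1, or about inseparable points.

### 1.3 Idea of proof

As in [GSYY], we approximate $v$ by better valuations and prove a continuity estimate that is uniform in the point. Their estimate involves the canonical distance on a Berkovich curve, in which classical points are infinitely far away. Ours is arithmetic and reaches these points.

**Steps 1–3: Reduce to uniform continuity.** Move $t$ to a generic point of the polydisc of radius $e^{-s}$ around it. This gives a new embedding $\iota_s$ of $F$. Let $\Phi_s$ be the average of a test function over a Galois orbit at $\iota_s$. For fixed $s$, equidistribution follows from the theory of Fekete points. It remains to bound $|\Phi_s-\Phi_{2s}|$, uniformly in the orbit, by a quantity summable over $s=2^i$.

**Step 4: Express the average by a matrix.** Restrict sections of degree $N=O(s^2)$ to the orbit, and let $\Gamma$ be the matrix of multiplication by the $\sigma_i^\ell$, with $\ell$ a small multiple of $s$. The largest minor of $\iota_s\Gamma$ determines $\Phi_s$, up to an error governed by two interpolation determinants. In suitable bases these determinants have size $O(\log N)$ per row. Such bases were introduced by Baker [Bak] on $\mathbb P^1$ and by Looper [Loo] in general. The Diophantine condition then keeps the determinants from being too small.

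**Steps 5–6: Move the matrix.** The conjugates are multivalued functions of $t$, with uncontrolled ramification. The entries of $\Gamma$, however, are rational functions, and all its minors have a common denominator of small size. A minor of order $j$ of $\Gamma(\tau')-\Gamma(\tau)$ vanishes to order $j$ along $\tau'=\tau$. The Schwarz lemma turns this into the required bound.

### 1.4 Notation and terminology

Varieties are integral, but need not be geometrically integral. Replacing $v$ by an equivalent valuation changes none of our assertions. We therefore assume that $v$ is induced by an embedding into $\mathbb C$, or is non-archimedean and takes the value $e^{-1}$.

The letter $C$ denotes positive constants that may change from line to line. They may depend on $v,t,(X,f,L),V,y$ and the test function. They never depend on $s,N,\ell$ or the varying points.

## 2 Diophantine valuations

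### 2.1 Sizes and levels

The size is non-negative and additive in products. Recall that the logarithm of the sum of the absolute values of the coefficients of a complex polynomial $P$ differs from $m(P)$ by $O(\deg P)$.

Put $F_0=\mathrm{Frac}(A)$. Call an absolute value $w$ on $\overline F$ *admissible* if it is trivial on $k$ when $k$ is a field, and is either non-archimedean or induced by an embedding into $\mathbb C$. Set
$$H_w=c_w\max(1,|t_1|_w,\dots,|t_b|_w),$$
with $c_w=2$ for archimedean $w$ and $c_w=1$ otherwise. We say that $\alpha\in\overline F$ has *level at most $T$* if $|\alpha|_w\le H_w^T$ for all admissible $w$.

Levels are invariant under conjugation over $F_0$, and they add in products. A sum of $j$ elements of level at most $T$ has level at most $T+\log_2j$. Elements integral over $A$ have finite level.

**Lemma 2.1.1.** *Let $E/F_0$ have degree $d$, and let $\alpha\in E^\times$ have level at most $T$. Then $N_{E/F_0}(\alpha)$ lies in $A$ and has size at most $2dT$.*

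*Proof.* The norm has level at most $dT$. The absolute values attached to prime elements of $A$ have $H_w=1$, so the norm lies in $A$. The absolute value $e^{\deg}$ bounds its degree by $dT$. If $k=\mathbb Z$, the points with algebraically independent coordinates are dense in the unit torus, and they bound its logarithmic Mahler measure by $dT\log2$. ∎

Let $t'$ be another transcendence basis, and choose $0\ne D\in A$ with every $Dt_i'$ integral over $A$. If $P$ has size at most $T$, then $D^{\lceil T\rceil}P(t')$ has level $O(T)$. Taking its norm gives
$$-\log|P(t')|_v\le\phi_v(CT)+CT.$$
So Definition 1.2.1 is independent of $t$.

### 2.2 Examples

**Proposition 2.2.1.** *Fully transcendental valuations in the sense of [GSYY] have finite type. So do almost all the embeddings in Corollary 1.2.3(1), and all those in Corollary 1.2.3(2) outside a set of Hausdorff dimension zero.*

*Proof.* Let $v$ be fully transcendental. By [GSYY, Lem. 2.3.3], each $t_i$ is at positive distance from the algebraic closure of $\mathrm{Frac}(k)(t_1,\dots,t_{i-1})$. Factoring $P$ as a polynomial in $t_b$ gives $|P|_v\ge e^{-C\deg P}|P_1|_v$, where $P_1$ is its leading coefficient. Induction gives $\phi_v(T)=O(T)$.

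Next consider a polynomial $P$ in one variable, of degree at most $T$, whose largest coefficient has absolute value $\|P\|$. For $\tau$ in a bounded set,
$$|P(\tau)|\ge e^{-CT}\|P\|\prod_{P(\alpha)=0}\min(1,|\tau-\alpha|).\tag{2.1}$$
By induction on $b$, a polynomial in $b$ variables therefore satisfies $|P|\ge\epsilon^{bT}\|P\|$ on a fixed bounded subset of $K^b$, outside a set of measure $O(T\epsilon)$.

There are at most $\exp(CT^{b+1})$ nonzero integer polynomials of size at most $T$, and each has $\|P\|\ge e^{-CT}$. Take $\epsilon=\exp(-T^{b+2})$. By Borel–Cantelli, almost every point of $K^b$ has algebraically independent coordinates and transcendence measure $O(T^{b+3})$. The map $t$ is étale on a dense open subset of $Y$, so the assertion for $Y(K)$ follows.

For $b=1$, (2.1) shows that a transcendental number not of finite type lies, for infinitely many integers $T$, in one of $\exp(CT^2)$ discs of radius $\exp(-T^3)$. Such numbers form a set of Hausdorff dimension zero. ∎

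Thus Theorem 1.2.2 implies Corollary 1.2.3.

### 2.3 A Liouville inequality on small polydiscs

In the rest of §2 and in §3, assume that
$$F=\mathrm{Frac}(A),\qquad |t_i|_v\le1\ \text{ for all }i.\tag{2.2}$$
We reduce to this case in §4.1.

If $v$ is archimedean, put $\Omega=\mathbb C$ and $\varpi=e^{-1}$, and let $\zeta=(\zeta_1,\dots,\zeta_b)$ be uniformly distributed on the unit torus. If $v$ is non-archimedean, choose $\varpi\in F$ with $|\varpi|=e^{-1}$. In this case let $\zeta$ be a tuple of variables, give $F_v(\zeta)$ the Gauss norm, and let $\Omega$ be a complete algebraically closed extension.

For a positive integer $s$, the rule
$$\iota_s(t)=t+\varpi^s\zeta$$
defines, almost surely, an embedding $F\to\Omega$ over $k$. Let $\iota_\infty$ be the given embedding $F\subset\Omega$. Extend each $\iota_s$, $s\le\infty$, to $\overline F$ uniformly at random among all extensions. We write $\mathbb E$ for expectation. In the non-archimedean case it is simply a Galois average.

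**Theorem 2.3.1** (Liouville inequality). *Let $v$ be Diophantine. There is $\gamma>2$ such that, with $\eta(s)=(\log s)^{-\gamma}$, we have for all large $s$ and all nonzero $Q\in A$*
$$\mathbb E\log|\iota_sQ|\ge-\eta(s)\,s\,\mathrm{size}(Q).\tag{2.3}$$
*If $v$ has finite type, this holds with $\eta(s)=s^{-\gamma}$ for some $0<\gamma<1$.*

The bound is linear in the size, however large $Q$ is compared with $s$. By Lemma 2.1.1, it implies
$$\mathbb E\log|\iota_s\alpha|\ge-2\eta(s)\,s\,T\qquad\text{for }\alpha\in\overline F^\times\text{ of level at most }T.\tag{2.4}$$

The proof uses resultants, as in Gelfond's transcendence criterion [Gel]. Write $\lambda_s(Q)=-\mathbb E\log|\iota_sQ|$.

**Lemma 2.3.2.** *There are constants $C_1\ge4$ and $0<c_1<1$ with the following property. Suppose that $0<\eta\le1$, $\eta^2s\ge C_1$ and $\lambda_s(Q)>\eta s\,\mathrm{size}(Q)$. Then $Q$ is non-constant, and one of the following holds.*

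1. *Some nonzero $P\in A$ has size at most $8/\eta$ and satisfies $-\log|P|_v\ge\sqrt s$.*
2. *Some nonzero $Q_1\in A$, involving fewer variables than $Q$, satisfies $\lambda_s(Q_1)>c_1\eta^2s\,\mathrm{size}(Q_1)$.*

*Proof.* For $\sum c_\alpha U^\alpha\in\Omega[U_1,\dots,U_b]$, let $\|\cdot\|_s$ be the sum of the numbers $|c_\alpha|e^{-s|\alpha|}$ in the archimedean case, and their maximum otherwise. This norm is submultiplicative. For $P\in A$, put $\|P\|_s=\|P(t+U)\|_s$. Then
$$|\lambda_s(P)+\log\|P\|_s|\le C\deg P,\qquad |P|_v\le\|P\|_s\le\|P\|_0\le e^{C\,\mathrm{size}(P)}.$$

Both $\lambda_s$ and the size are additive, and both vanish on units. So some irreducible factor $P$ of $Q$ satisfies $\lambda_s(P)>\eta sT$, where $T=\mathrm{size}(P)$. Constants satisfy $\lambda_s(P)\le CT$. Hence, for $C_1$ large, $P$ is non-constant, $T\ge1$, and
$$\log\|P\|_s\le-\tfrac34\eta sT.$$
If $T\le8/\eta$, we have (1).

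Suppose $T>8/\eta$. Since $P$ is irreducible and $\mathrm{Frac}(k)$ is perfect, some partial derivative is nonzero, say $P'=\partial P/\partial t_1$. We have
$$\log\|P'\|_s\le s+\log T+\log\|P\|_s\le-\tfrac12\eta sT.$$
Let $d=\deg_{t_1}P$. Let $Q_1$ be the resultant of $P$ and $P'$ in $t_1$, formed with degrees $d$ and $d-1$. It is nonzero. It is a Sylvester determinant of order $\rho=2d-1<2T$, so $\mathrm{size}(Q_1)\le C\rho T$.

Resultants are invariant under translation. We may therefore form the Sylvester matrix from the expansions of $P(t+U)$ and $P'(t+U)$ in powers of $U_1$. In either expansion the coefficient $a_i$ of $U_1^i$ satisfies
$$\|a_i\|_s\le\min\big(e^{CT},\,e^{si-\eta sT/2}\big).$$
Index the rows by the powers $U_1^i$, $0\le i<\rho$. Row $i$ contains only coefficients of index at most $i$. At least $\eta\rho/8$ rows have $i\le\eta T/4$, and their entries have norm at most $e^{-\eta sT/4}$. Thus
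$$\lambda_s(Q_1)\ge\rho T\,(\eta^2s/32-C)>\rho T\eta^2s/64.$$
This gives (2). ∎

*Proof of Theorem 2.3.1.* Suppose (2.3) fails for $\eta=\eta(s)$, and that $\eta^{2^{b+1}}s$ is large. Apply the lemma repeatedly, with $\eta_0=\eta$ and $\eta_{i+1}=c_1\eta_i^2$. The number of variables decreases and cannot reach zero, so (1) occurs at some stage $i\le b-1$. Therefore
$$\phi_v\big(C\eta^{-2^{b-1}}\big)\ge\sqrt s.$$
This is false for large $s$ if $\eta=(\log s)^{-\gamma}$ and $2^{b-1}\gamma\delta<1$. Since $\delta<2^{-b}$, we can take $\gamma>2$. If $v$ has finite type, it is false for $\eta=s^{-\gamma}$ with $\gamma$ small. ∎

We fix such a function $\eta$. It is decreasing, and $s\eta(s)\ge1$ for large $s$.

## 3 Preliminaries on dynamics and determinants

### 3.1 Bounded lifts

Replace $L$ by a multiple so that
$$R=F\oplus\bigoplus_{N\ge1}H^0(X,NL)$$
is generated over $F$ by a basis $(z_i)$ of $R_1$. This decreases $\omega$ by at most a constant factor. The polarization gives a ring homomorphism $f^*:R\to R$ multiplying degrees by $q$, hence an endomorphism $\hat f$ of the cone $\hat X=\mathrm{Spec}\,R$. For a point $u$ of the cone over a valued field, write $\|u\|=\max_i|z_i(u)|$.

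Choose $z_*\in R_1$ and a lift $\hat y$ of $y$ with $z_*(\hat y)=1$. Let $\mathcal P$ be the set of nonzero $u\in\hat X(\overline F)$ that are preperiodic under $\hat f$, or for which some $\hat f^J(u)$ is conjugate to $\hat y$. Put $J(u)=\infty$ in the first case. Otherwise let $J(u)$ be the least such $J$.

Every preperiodic point of $X$ lifts to $\mathcal P$, since a relation $\hat f^i(u)=c\hat f^j(u)$ with $i\ne j$ can be rescaled to have $c=1$. Every iterated preimage of $y$ also lifts to $\mathcal P$.

**Lemma 3.1.1.** *After multiplying the $z_i$ by a nonzero element of $A$, all the coordinates $z_i(u)$, $u\in\mathcal P$, have level at most $C$.*

*Proof.* The sections $f^*z_j$ have no common zero. The Nullstellensatz gives identities $Dz_i^c=\sum_jh_{ij}f^*z_j$, where $0\ne D\in A$ and the $h_{ij}\in A[z]$ are homogeneous of degree $c-q$. We may assume that every $Dz_i(\hat y)$ is integral over $A$. For admissible $w$, we obtain
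$$|D|_w\|u\|_w^q\le H_w^C\|\hat f(u)\|_w.$$
For $u\in\mathcal P$, take a point $u'$ of largest $w$-norm in the finite set $\{\hat f^j(u):0\le j\le J(u)\}$. Either $u'$ is conjugate to $\hat y$, or $\|\hat f(u')\|_w\le\|u'\|_w$. In both cases $|D|_w\|u'\|_w\le H_w^C$, after enlarging $C$. ∎

Any finitely many elements of $F$ have bounded images under $\iota_s$, uniformly for large $s\le\infty$. Thus, on the base change of the punctured cone by $\iota_s$, the difference $\log\|\hat f(u)\|-q\log\|u\|$ is uniformly bounded. The Green function
$$G(u)=\lim_j q^{-j}\log\|\hat f^j(u)\|$$
satisfies $G\circ\hat f=qG$ and
$$|G-\log\|\cdot\||\le C,\qquad |G(\iota_su)|\le Cq^{-J(u)}\quad(u\in\mathcal P).\tag{3.1}$$
The canonical norm of $\beta\in R_N$ at the point under $u$ is $|\beta(u)|e^{-NG(u)}$.

### 3.2 Sections of logarithmic level

The ring $R$ is a finite module over $f^*R$. Fix an integer $c_0$ such that:

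- monomials of degree at most $c_0$ generate this module;
- forms of degree $c_0$ cut out the closed point under $y$;
- $R_j=z_*^{\,j-c_0}R_{c_0}$ modulo the ideal of that closed point, for all $j\ge c_0$.

The last condition can be met because multiplication by $z_*$ is injective modulo this ideal, and the graded pieces of the quotient have bounded dimension.

A *standard product* of degree $N$ is an element
$$M_0\cdot f^*M_1\cdots(f^j)^*M_j\in R_N,\qquad j\le\log_qN,$$
where the $M_i$ are monomials of degree at most $c_0$. For a closed subvariety $Z\subset X$, let $W_N(Z)$ be the quotient of $R_N$ by the sections vanishing on $Z$. Part (1) below is a variant of the construction in [Loo, §2.2].

**Lemma 3.2.1.** *There is a constant $C_0$ such that the following hold for $N\ge2$.*

1. *Standard products span $R_N$. Their canonical supremum norms at $\iota_s$ are at most $N^{C_0}$ for large $s$. Their values at $u\in\mathcal P$ have level at most $C_0\log N$ whenever $N\le q^{J(u)}$.*
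2. *Let $u\in\mathcal P$ lie over the closed point $Z$. Then $W_N(Z)$ is spanned by sections whose values at $u$ and its conjugates have level at most $C_0\log N$.*

*Proof.* We have $R_N=\sum_M M\cdot f^*R_{(N-\deg M)/q}$, summed over the monomials of degree at most $c_0$ for which the index is a non-negative integer. Iterating shows that standard products span. There are $O(\log N)$ factors. Each has bounded canonical norm by (3.1), and bounded level at $u$ by Lemma 3.1.1. This proves (1).

For (2), we may assume $N>q^J$, where $J=J(u)$. Stop the iteration after $J$ steps. The remaining factor lies in $(f^J)^*R_j$ for some $j$. Modulo the ideal of $Z$, it is a linear combination of sections $(f^J)^*(z_*^iM)$ with $\deg M\le c_0$. The value of such a section at $u$ is conjugate to $M(\hat y)$, so it has bounded level. ∎

### 3.3 Minors

For a matrix $B$ over $\Omega$, let $\Psi(B)$ be the logarithm of the largest absolute value of a minor of $B$, of any order. We include the empty minor $1$. For matrices with at most $d$ rows and columns,
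$$\Psi(BB')\le\Psi(B)+\Psi(B')+2d,\qquad\Psi(B+B')\le\Psi(B)+\Psi(B')+2d.\tag{3.2}$$
Indeed, the Cauchy–Binet and Laplace expansions write each minor on the left as a signed sum of at most $4^d$ products of minors. Also, $\Psi$ is additive on block diagonal matrices. For invertible $B$, Jacobi's formula for complementary minors gives
$$\Psi(B^{-1})=\Psi(B)-\log|\det B|.\tag{3.3}$$

### 3.4 Fekete tuples

We use the following known result.

**Theorem 3.4.1** ([BBW], [BE], [BGM]). *Let $V$ be a reduced projective scheme of pure dimension $n\ge1$ over $\Omega$, and let $L$ be ample with a continuous semipositive metric. Put $r_N=h^0(V,NL)$. Suppose that, along a sequence $N\to\infty$, we have points $p_1,\dots,p_{r_N}\in V(\Omega)$ and sections $\beta_1,\dots,\beta_{r_N}$ of $NL$, of supremum norm at most $1$, with*
$$\log\|\det(\beta_j(p_i))\|\ge-o(Nr_N).$$
*Then $r_N^{-1}\sum_i\delta_{p_i}$ converges to $c_1(\overline L)^n/\deg_L(V)$.*

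The determinant has norm at most $r_N!$ everywhere, so the hypothesis says that the tuples are asymptotically Fekete. The non-archimedean case is [BE, Thm. D], whose differentiability hypothesis is supplied by [BGM, Thm. A]. As noted in [Loo, §3.2], its proof applies to asymptotically Fekete tuples.

Over $\mathbb C$, [BBW] treats big line bundles on manifolds, and the singular case reduces to this as follows. Lift the points to a resolution $\tilde V$. The sections of $NL$ on $\tilde V$ vanishing at these points form a space of dimension $o(r_N)$. Adjoin a tuple maximizing the determinant for this space, together with its Lagrange basis, normalized to have supremum norms $1$. The enlarged matrix is block triangular, and the norm of its determinant is unchanged. By Laplace expansion, the points on each component of $\tilde V$ are asymptotically Fekete.

## 4 Equidistribution at Diophantine valuations

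We now prove Theorem 1.2.2.

### 4.1 Step 1: Choose the test functions

Fubini–Study functions form a group that is stable under maxima and contains a nonzero constant. They also separate points. Indeed, two distinct points of $X_v^{\rm an}$ are separated by $|\sigma/\sigma'|$ for two sections of some very ample $aL$, which we may take over $F$ by density. Adjoining a very small multiple of a basis of $H^0(X,aL)$ to each of $\sigma$ and $\sigma'$ gives a Fubini–Study function separating them. By the lattice form of Stone–Weierstrass, it suffices to test convergence on Fubini–Study functions $g$.

We next reduce to (2.2). Choose a separating transcendence basis, and invert some of its elements so that $|t_i|_v\le1$. Regard $X$ and $V$ as varieties over $F_0$. The points $x_m$ remain separable and generic, and $\omega$ is unchanged. The new analytic space is the disjoint union of the $X_w^{\rm an}$ over the extensions $w$ of $v|_{F_0}$ to $F$. On $X_v^{\rm an}$, both new measures are the old ones multiplied by $[F_v:(F_0)_v]/[F:F_0]$.

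By weak approximation, choose $\alpha\in F$ very small at $v$ and very large at the other $w$. Adjoin $\alpha$ times a basis of $H^0(X,aL)$ to both families defining $g$. The resulting function equals $g$ on $X_v^{\rm an}$ and vanishes on the other components. So both parts of the theorem over $F_0$ imply them over $F$, and we assume (2.2).

Let $\sigma_1,\dots,\sigma_h\in R_a$ be one of the two families defining $g$. After clearing denominators in both families, the values $\sigma_i(u)$, $u\in\mathcal P$, have bounded level. By the Nullstellensatz, $\log\max_i|\sigma_i|-a\log\|\cdot\|$ is bounded at $\iota_s$, uniformly for large $s$. By (3.1), we can choose $\kappa\in\Omega^\times$ such that
$$\varphi=\log\max_i|\kappa\sigma_i|\qquad\text{satisfies}\qquad0\le\varphi(\iota_su)\le C\tag{4.1}$$
for all $u\in\mathcal P$ and all large $s\le\infty$. Take the same $\kappa$ for both families.

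The function $\varphi-aG$ descends from the cone to $X$. Let $\mu_s$ be the equilibrium measure on the base change of $V$ by $\iota_s$, and define
$$\Phi_s(u)=\mathbb E\,\varphi(\iota_su),\qquad I_s=\mathbb E\int(\varphi-aG)\,d\mu_s.$$
Conjugate points have the same $\Phi_s$. Choose lifts $\hat x_m\in\mathcal P$ of the $x_m$. Since the sequence is generic, $J(\hat x_m)\to\infty$.

The quantity $\int g\,d\mu_{x_m,v}-\int g\,d\mu_{V,v}$ is the difference of the quantities $\Phi_\infty(\hat x_m)-I_\infty$ for the two families. It therefore suffices to estimate the latter.

### 4.2 Step 2: Equidistribution at the nearby embeddings

**Proposition 4.2.1.** *For each sufficiently large finite $s$, we have $\Phi_s(\hat x_m)\to I_s$.*

*Proof.* Pass to a subsequence along which $\Phi_s(\hat x_m)$ has a limit $\Lambda$. The variety $V$ has a dense set of separable points, so it is geometrically reduced. The conjugates of the terms in any tail of the sequence are dense in $V_{\overline F}$.

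Let $N$ run through large powers of $2$. Choose a basis $\beta_1,\dots,\beta_r$ of $W_N(V)=H^0(V,NL)$ consisting of standard products. By density, there are conjugates $u_1,\dots,u_r$ of lifts $\hat x_m$, with $m\ge N$ and $q^{J(\hat x_m)}\ge N$, such that
$$\Delta=\det(\beta_j(u_i))\ne0.$$
This determinant has level $O(r\log N)$. Hence $Y_N=Cr\log N-\log|\iota_s\Delta|$ is non-negative for suitable $C$, and (2.4) gives $\mathbb EY_N\le Cs\,r\log N$. It follows that $\sum_N\mathbb EY_N/(Nr)$ converges. So $Y_N=o(Nr)$ almost surely.

The $\beta_j$ have supremum norms at most $N^{C_0}$, and $N|G(\iota_su_i)|\le C$. Theorem 3.4.1 therefore applies almost surely, after rescaling the sections. It gives
$$\frac1r\sum_i\varphi(\iota_su_i)\longrightarrow\int(\varphi-aG)\,d\mu_s.$$
Taking expectations, by bounded convergence, gives $\Lambda=I_s$. ∎

**Lemma 4.2.2.** *As $s\to\infty$, we have $I_s\to I_\infty$, and $\Phi_s(u)\to\Phi_\infty(u)$ for each $u\in\mathcal P$.*

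*Proof.* Spread $V$ out to a flat projective scheme over a non-empty open subset $S$ of $\mathrm{Spec}\,A$. After shrinking $S$, the function $\varphi-aG$ is, up to a constant, $-\log\|1\|$ for an integrable adelic line bundle $\overline M$ with trivial underlying bundle. The Deligne pairing $\langle\overline M,\overline L,\dots,\overline L\rangle$ is an adelic line bundle on $S$ [YZ, Thm. 4.1.3], so its metric is continuous on $(S/k)^{\rm an}$. For this metric, $-\log\|1\|$ is the integral along the fibre [YZ, §4.2.2 and Thm. 4.6.2]; compare [GSYY, §3.2]. The absolute values $|\iota_s(\cdot)|$ converge to $v$ in $(S/k)^{\rm an}$, uniformly in $\zeta$. This proves the first assertion.

For the second, choose $d\ge1$ so that all the $\sigma_i(u)^d$ lie in a separable extension $F(\alpha)$. They are polynomials in $\alpha$ over $F$. The coefficients of these polynomials, and of the minimal polynomial of $\alpha$, converge under $\iota_s$. The assertion follows from the continuity of roots. ∎

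### 4.3 Step 3: Reduce to uniform continuity

Put
$$\varepsilon(s)=\sum_{i\ge0}\eta(2^is)\log(2^is).$$
This is $O((\log s)^{2-\gamma})$ in the first case of Theorem 2.3.1, and $O(s^{-\gamma}\log s)$ in the second. In both cases it tends to zero.

**Theorem 4.3.1** (uniform continuity). *For all large $s$, and all $u\in\mathcal P$ lying over a separable point of $X$,*
$$|\Phi_\infty(u)-\Phi_s(u)|\le C\varepsilon(s).$$

No genericity is assumed here, and the bound does not depend on the degree of the point.

*Proof of Theorem 1.2.2(1) by Theorem 4.3.1.* By Proposition 4.2.1,
$$\limsup_m|\Phi_\infty(\hat x_m)-I_\infty|\le C\varepsilon(s)+|I_s-I_\infty|.$$
Let $s\to\infty$ and apply Lemma 4.2.2. ∎

### 4.4 Step 4: Express the average by a matrix

Let $N\ge2$ and $\ell\ge1$, and put $N'=N+a\ell$. Let $Z\subset X$ be a closed subvariety, and put
$$r=\dim W_N(Z),\qquad r'=\dim W_{N'}(Z),\qquad \mathcal E=r'\log N'.$$
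Multiplication by a section not vanishing on $Z$ is injective. Hence $r\le r'\le C(N')^{\dim X}$.

**Definition 4.4.1.** A *frame* on $Z$ consists of sections $\beta_1,\dots,\beta_r\in R_N$ and $\beta'_1,\dots,\beta'_{r'}\in R_{N'}$, and points $u_1,\dots,u_r,u_1',\dots,u'_{r'}$ of $\mathcal P$ over $Z$, such that:

1. the matrices $B=(\beta_j(u_i))_{j,i}$ and $B'=(\beta'_j(u'_i))_{j,i}$ are invertible;
2. each of these sections has level at most $C_0\log N'$ at each of these points.

The sections of a frame give bases of $W_N(Z)$ and $W_{N'}(Z)$. Define $r\times r'$ matrices $\Gamma_1,\dots,\Gamma_h$ over $F$ by
$$\sigma_\nu^\ell\,\beta_j=\sum_i(\Gamma_\nu)_{ji}\,\beta_i'\quad\text{in }W_{N'}(Z).$$
Stack them to form an $hr\times r'$ matrix $\Gamma$. It depends on the sections of the frame, but not on its points. Put
$$\Theta_s=\mathbb E\,\Psi(\kappa^\ell\iota_s\Gamma).$$

**Proposition 4.4.2.** *For every frame and all large $s$,*
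$$\ell\sum_{i=1}^r\Phi_s(u_i)-Cs\eta(s)\mathcal E\ \le\ \Theta_s\ \le\ \ell\sum_{i=1}^{r'}\Phi_s(u_i')+Cs\eta(s)\mathcal E.$$

*Proof.* Apply $\iota_s$ to everything and omit it from the notation. Let $B^*=(\beta_j'(u_i))_{j,i}$. The absolute value $w=|\iota_s(\cdot)|$ is admissible, with $H_w\le4$. So $\Psi(B)$, $\Psi(B')$ and $\Psi(B^*)$ are at most $C\mathcal E$.

The entries in column $i$ of $\kappa^\ell\Gamma B'$ are $(\kappa\sigma_\nu(u_i'))^\ell\beta_j(u_i')$. They have absolute value at most $(N')^Ce^{\ell\varphi(u_i')}$. Since $\varphi(u_i')\ge0$,
$$\Psi(\kappa^\ell\Gamma B')\le\ell\sum_i\varphi(u_i')+C\mathcal E.$$
Multiplying by $(B')^{-1}$ and using (3.2) and (3.3), we get
$$\Psi(\kappa^\ell\Gamma)\le\ell\sum_i\varphi(u_i')-\log|\det B'|+C\mathcal E.$$

In the other direction, $B^{-1}\Gamma_\nu B^*$ is diagonal with entries $\sigma_\nu(u_i)^\ell$. Thus
$$\mathrm{diag}(B^{-1},\dots,B^{-1})\cdot\kappa^\ell\Gamma\cdot B^*$$
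is a stack of $h$ diagonal matrices. For each column, select a row containing its largest entry. The resulting minor has absolute value $\exp(\ell\sum_i\varphi(u_i))$. Therefore
$$\ell\sum_i\varphi(u_i)\le\Psi(\kappa^\ell\Gamma)-h\log|\det B|+C\mathcal E.$$

Both determinants are nonzero and have level $O(\mathcal E)$. Take expectations and apply (2.4). ∎

### 4.5 Step 5: Move the matrix

**Lemma 4.5.1** (common denominator). *There is a nonzero $D\in A$ such that, for every $j\ge0$ and every nonzero minor $\xi$ of $\Gamma$ of order $j$,*
$$D\xi\in A,\qquad\mathrm{size}(D\xi)\le C(\mathcal E+j\ell).$$
*In particular, $\mathrm{size}(D)\le C\mathcal E$.*

*Proof.* Let $D$ be the least common denominator of all the minors in the factorial ring $A$. Put $\Delta'=\det B'$. Up to sign, $\xi\Delta'$ is the determinant formed from $j$ rows of $\Gamma B'$ and $r'-j$ rows of $B'$. The former rows have entries $\sigma_\nu(u')^\ell\beta(u')$, of level $O(\ell+\log N')$. The latter have level $O(\log N')$. So $\xi\Delta'$ has level $O(\mathcal E+j\ell)$.

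Let $d=[F(\Delta'):F]$, and let $Q\in A$ be the norm of $\Delta'$. By Lemma 2.1.1, $\xi^dQ$ lies in $A$ and has size at most $Cd(\mathcal E+j\ell)$. Since this holds for every $\xi$, the element $D^d$ divides $Q$. Hence $(D\xi)^d$ divides $\xi^dQ$ in $A$. The size is additive and non-negative, so the bound follows. ∎

**Proposition 4.5.2.** *There is $c_2>0$ such that, for all large $s$ and every frame with $\ell\le c_2s$,*
$$|\Theta_s-\Theta_{2s}|\le Cs\eta(s)\mathcal E.$$

*Proof.* Regard the entries of $\Gamma$ as rational functions on $\Omega^b$. Put
$$\tau=\iota_s(t),\qquad\tau'=\iota_{2s}(t),\qquad\tau_\lambda=\tau+\lambda(\tau'-\tau).$$
Fix $j$ rows and $j$ columns, and let $M(\lambda)$ be the corresponding minor of $\Gamma(\tau_\lambda)-\Gamma(\tau)$. Consider
$$H(\lambda)=D(\tau)D(\tau_\lambda)M(\lambda).$$
This is a signed sum of at most $4^j$ products $(D\xi)(\tau_\lambda)\cdot(D\xi')(\tau)$, where $\xi$ and $\xi'$ are minors of $\Gamma$ whose orders add up to $j$. In particular, $H$ is a polynomial.

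For $|\lambda|\le e^s$, the coordinates of $\tau_\lambda$ have absolute value at most $4$. So Lemma 4.5.1 gives
$$|H(\lambda)|\le e^{C(\mathcal E+j\ell)}\qquad(|\lambda|\le e^s).$$
Since $D(\tau)\ne0$, every entry of $\Gamma(\tau_\lambda)-\Gamma(\tau)$ is regular and zero at $\lambda=0$. Thus $H$ vanishes there to order at least $j$. The Schwarz lemma, valid in both the archimedean and non-archimedean cases, gives
$$|\kappa|^{j\ell}|H(1)|\le\exp\big(C\mathcal E+j(C\ell-s)\big).$$
Choose $c_2$ so that $C\ell\le s$. Taking the maximum over all minors, including the empty one, yields
$$\Psi\big(\kappa^\ell\Gamma(\tau')-\kappa^\ell\Gamma(\tau)\big)\le C\mathcal E-\log|\iota_sD|-\log|\iota_{2s}D|.$$
By (2.3), the right side has expectation at most $Cs\eta(s)\mathcal E$. Now apply the second inequality of (3.2) in both directions. ∎

### 4.6 Step 6: Prove uniform continuity and the error term

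*Proof of Theorem 4.3.1.* Let $Z$ be the closed point under $u$, and put $\ell=\lfloor c_2s\rfloor$. The dimensions of $W_{ja\ell}(Z)$, for $1\le j\le s+1$, are non-decreasing and lie between $1$ and $Cs^{2\dim X}$. So for some $j\le s$, the degrees $N=ja\ell$ and $N'=N+a\ell$ satisfy
$$\frac{r'}r\le(Cs^{2\dim X})^{1/s}\le1+\frac{C\log s}s,\qquad\log N'\le C\log s.$$

Choose bases of $W_N(Z)$ and $W_{N'}(Z)$ as in Lemma 3.2.1(2). Since $Z$ is separable, $Z_{\overline F}$ is reduced. Evaluation at the conjugates of $u$ therefore spans the duals of both spaces over $\overline F$. We obtain a frame all of whose points are conjugate to $u$.

Apply Proposition 4.4.2 to this frame at $s$ and at $2s$. Using (4.1), we find
$$\Big|\Phi_{s'}(u)-\frac{\Theta_{s'}}{\ell r}\Big|\le C\Big(\frac{r'}r-1\Big)+\frac{Cs\eta(s)\mathcal E}{\ell r}\le C\eta(s)\log s\qquad(s'=s,\,2s).\tag{4.2}$$
Together with Proposition 4.5.2, this gives
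$$|\Phi_s(u)-\Phi_{2s}(u)|\le C\eta(s)\log s.$$
Sum this over $s,2s,4s,\dots$ and use Lemma 4.2.2. ∎

This completes the proof of Theorem 1.2.2(1).

*Proof of Theorem 1.2.2(2).* Take $\eta(s)=s^{-\gamma}$. Let $x$ be a term of the sequence, with lift $u$. We may assume that $\omega(x)$ is large.

If $J=J(u)$ is finite, some form of degree $c_0$ vanishes at $y$ but not on $f^J(V)$. Pulling it back shows that $\omega(x)\le c_0q^J$.

Put $N=s^2$ and $\ell=\lfloor c_2s\rfloor$, where $s$ is the largest integer for which $N'<\omega(x)/c_0$. Then $s$ is comparable to $\omega(x)^{1/2}$, and $N'\le q^{J(u)}$. Take $Z=V$, and choose bases consisting of standard products. The Hilbert polynomial of $V$ gives $r'/r=1+O(1/s)$.

We complete these bases to a frame in two ways. First, in degrees $N$ and $N'$, a section vanishes at $x$ exactly when it vanishes on $V$. So the points can all be taken conjugate to $u$. Second, as in Proposition 4.2.1, they can be taken conjugate to lifts $\hat x_m$ with $m$ arbitrarily large.

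The number $\Theta_s$ is the same for all these frames. The estimate (4.2), together with Proposition 4.2.1 for the second choice, shows that both $\Phi_s(u)$ and $I_s$ are within $C\eta(s)\log s$ of $\Theta_s/(\ell r)$.

Finally, apply Theorem 4.3.1 to $\hat x_m$ and let $m\to\infty$. This gives $|I_\infty-I_s|\le C\varepsilon(s)$. Combining the estimates,
$$|\Phi_\infty(u)-I_\infty|\le|\Phi_\infty(u)-\Phi_s(u)|+|\Phi_s(u)-I_s|+|I_s-I_\infty|\le Cs^{-\gamma}\log s.$$
The assertion follows with $c=\gamma/3$. ∎
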